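# Legendrian surgery does not preserve tightness in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$, the contact open book with page $T^*S^n$ and monodromy any even power of the Dehn twist is tight, including the negative powers. So in every odd dimension at least five, one Legendrian surgery can turn a closed tight contact manifold into an overtwisted one. In the same dimensions there are closed tight contact manifolds with vanishing contact homology.

## 1. Introduction

A contact manifold is *tight* if it is not overtwisted in the sense of Borman–Eliashberg–Murphy [BEM]. We settle two questions about tightness in higher dimensions.

**Does Legendrian surgery preserve tightness?** For closed 3-manifolds it does, by Wand's theorem [W]. Honda had given a 3-dimensional counterexample with boundary [Ho]. In higher dimensions, Legendrian surgery preserves exact fillability and non-vanishing of contact homology, and both imply tightness. To my knowledge, the question for tightness itself was open in every dimension at least five.

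**Can a tight manifold have vanishing contact homology?** Overtwisted manifolds have vanishing contact homology [BvK, CMP]. Avdek found tight 3-manifolds with the same property [A2], and further 3-dimensional families appear in [LZ, ALZ]. Zhou asked for examples in all dimensions, and identified the lack of tightness criteria beyond contact homology as the main difficulty [Z, §1]. Avdek–Li–Zhou [ALZ] give higher-dimensional candidates and leave their tightness open.

Fix $n\ge2$. Let $\tau$ be the right-handed Dehn twist of $T^*S^n$, and let
$$Y_k=\operatorname{OB}(T^*S^n,\tau^k)$$
be the closed contact $(2n+1)$-manifold given by this open book. It is Stein fillable for $k\ge0$. For $k<0$ it is not exactly fillable [A1], and the sphere $Y_{-1}$ is overtwisted [CMP]. The 3-dimensional analogues are overtwisted for all $k<0$.

**Theorem 1.** *For every $n\ge2$ and every even $k$, the contact manifold $Y_k$ is tight.*

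**Corollary 2.** *In every odd dimension at least five:*

1. *a single Legendrian surgery on the closed tight manifold $Y_{-2}$ gives an overtwisted sphere;*
2. *the closed tight manifolds $Y_{-2},Y_{-4},\dots$ have vanishing contact homology over $\mathbb Q$.*

*Proof.* Legendrian surgery on the zero section of a page turns $Y_k$ into $Y_{k+1}$ [vK]. This gives (1). For $k<-1$, the resulting exact cobordism from $Y_k$ to $Y_{-1}$ induces a unital algebra map $CH(Y_{-1})\to CH(Y_k)$ [P]. Its source is zero [BvK], which gives (2). ∎

I do not decide the case of odd $k\le-3$.

**Method.** Our comparison of two disks parallels a construction of Roy [R]. He joins two copies of a Lagrangian disk in a page to form a Legendrian sphere, and shows that it is the unknot because its two halves are equivalent. He also follows Legendrian disks through a surgery region in an explicit 1-jet chart.

We use the same standard chart to follow an arbitrary Legendrian isotopy. When the isotopy crosses the core of a surgery, one copy of a cotangent fibre of the page is exchanged for another. The surgery twists one of the two copies. We show that suitably twisted sheaves still treat the two disks as equivalent. This gives an isotopy invariant that separates the unknot from its loose counterpart.

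The twisting is suggested by Seidel's observation that $\tau^2$ on $T^*S^2$ becomes trivial after a non-exact deformation [Se], and by its developments in [MS, Si]. The use of sheaves as Legendrian invariants, and their vanishing on stabilisations, come from [GKS, STZ].

**A possible conflict.** The introduction of Huang's preprint [Hu] announces an overtwistedness result for open books whose monodromy is a negative power of a Dehn twist. If it is meant to include even powers on $T^*S^n$, it contradicts Theorem 1. I have not examined that argument. Partly for this reason, §7 gives an independent proof of Theorem 1 in dimension five, by an explicit weak filling.

## 2. A surgery model

Put $Q=S^n\subset\mathbb R^{n+1}$ and $X=\mathbb R^{n+1}\setminus 0$. Identify $X$ with $Q\times\mathbb R$ by $v=\exp(z)\,x$.

Write $S^*\mathbb R^{n+1}=\{(v,q):|q|=1\}$, with contact form $q\cdot dv$. As in [R], the substitution $v=wq+p$ with $p\perp q$ identifies this space with $(J^1S^n,\,dw-p\cdot dq)$. The zero section becomes the fibre over $v=0$.

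On $S^*X$, let $\theta\in[0,\pi]$ be the angle between $v$ and $q$. For $0<\theta<\pi$, write $q=\cos\theta\,x+\sin\theta\,\eta$ with $(x,\eta)\in S^*Q$. A contact form is
$$\alpha=\exp(-z)\,q\cdot dv=\cos\theta\,dz+\sin\theta\;\eta\cdot dx.$$
The geodesic flow on $S^*Q$ is $g_t(x,\eta)=(x\cos t+\eta\sin t,\,-x\sin t+\eta\cos t)$.

Let $\beta:[0,\pi]\to\mathbb R$ be smooth and constant near each of $0,\pi/2,\pi$, with $\beta(0),\beta(\pi)\in\pi\mathbb Z$. Define
$$\Psi_\beta(x,\eta,z,\theta)=\big(g_{\beta(\theta)}(x,\eta),\,z+\gamma(\theta),\,\theta\big),\qquad \gamma'=-\beta'\tan\theta,\quad\gamma(\pi/2)=0.$$
The form $\eta\cdot dx$ pulls back to $\eta\cdot dx+d\beta$, so $\Psi_\beta^*\alpha=\alpha$. Near $\theta=0$ and $\theta=\pi$ the map has the form $(v,q)\mapsto\pm(cv,q)$ with $c>0$ constant. Hence $\Psi_\beta$ is a contactomorphism of $S^*X$.

These maps commute with translation in $z$, and $\Psi_\beta\Psi_{\tilde\beta}=\Psi_{\beta+\tilde\beta}$. If $\beta$ is a constant odd multiple of $\pi$, then $\Psi_\beta$ is the map $A(v,q)=(-v,-q)$.

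Fix a non-increasing $\beta_0$ equal to $\pi$ near $0$ and to $0$ on $[\pi/4,\pi]$. Put $\Psi=\Psi_{\beta_0}$.

The boundary of the standard neighbourhood $\{|v|\le1\}\subset J^1S^n$ is convex for the contact vector field $v\partial_v$. Its positive region $\{\theta<\pi/2\}$ is identified with $T^*S^n$ by $(q,p/w)$, and $|p/w|=\tan\theta$. On this region $\Psi$ induces rotation of the plane spanned by $q,p$ through the angle $\beta_0(\theta)$. This is the model Dehn twist or its inverse. On the rest of the boundary $\Psi$ is the identity.

Thus regluing the neighbourhood by $\Psi^a$ is contact $(\mp1/a)$-surgery as defined in [A1]. On the zero section of a page, it multiplies the monodromy by $\tau^{\pm a}$ [A1, vK]. The sign depends only on conventions and will not matter.

Now regard $X$ as $S^{n+1}$ minus its two poles. The manifold $S^*S^{n+1}$ consists of orthonormal pairs $(u,u')$ in $\mathbb R^{n+2}$. It carries the Brieskorn open book $\arg(u_0+iu_0')$, with page $T^*S^n$ and monodromy $\tau^2$ [vKN]. The cosphere fibres over the poles $u_0=\pm1$ are the zero sections of two pages.

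Reglue by $\Psi^a$ at one pole. Using the reflection $z\mapsto-z$, reglue by $\Psi^b$ at the other. The result is $Y_{2\pm(a+b)}$, and every even $k$ arises with **both $a$ and $b$ odd**.

Fix such $a,b$. Call the resulting manifold $Y$, and let $S\subset Y$ be the union of the two Legendrian cores. We will use only the following description.

- $Y\setminus S=S^*X$.
- The first core is the fibre over $0$ in a *surgery chart* $S^*\mathbb R^{n+1}\subset Y$. A point $y$ of this chart with $v\neq0$ is identified with $\Psi^a(y)\in S^*X$.
- The second core has the same description, with $b$ in place of $a$ and $-z$ in place of $z$.

## 3. Twisted sheaves

### Coefficients

We choose a commutative differential graded algebra $R$ and an invertible local system $\mathcal L$ of $R$-modules on $S^{n-1}$.

- For $n=2$, let $R=\mathbb Q$ and let $\mathcal L$ have monodromy $-1$.
- For $n\ge3$, let $R=\mathbb F_2[\kappa^{\pm1}]$, with zero differential and $\deg\kappa=2-n$. Characteristic two makes $R$ graded commutative for either parity of $n$. Glue $\mathcal L$ from the constant sheaves $R$ on two hemispheres, with clutching class $\kappa\in H^{2-n}(R)=\pi_{n-2}\operatorname{Aut}_R(R)$.

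Sheaves take values in the stable $\infty$-category of $R$-modules, and all functors are derived. In both cases $\mathcal L^{-1}\cong\mathcal L$. For every $R$-module $V$,
$$\Gamma(S^{n-1};\mathcal L\otimes V)=0.\tag{1}$$
Indeed, by Mayer–Vietoris this complex is the fibre of a map
$$V\oplus V\longrightarrow\Gamma(S^{n-2};V)=V\oplus V[2-n].$$
The map is triangular. Up to sign, its diagonal entries are $1,\kappa$ for $n\ge3$ and $1,2$ for $n=2$. So it is invertible.

### Microsupport

Write $SS(F)\subset T^*M$ for the microsupport of a sheaf on $M$, and $ss(F)\subset S^*M$ for the directions of its nonzero covectors. For a locally closed set $Z$, write $V_Z$ for the constant sheaf on $Z$ extended by zero.

We use the following facts from [KS, §§5.1–5.4]. They hold for unbounded complexes by [RS]; see [G, Part 1].

**(S1)** A sheaf is locally constant exactly when $ss(F)=\emptyset$. A sheaf on $M\times(\text{interval})$ is pulled back from $M$ exactly when all covectors in its microsupport vanish in the interval direction.

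**(S2)** Let $i:M'\hookrightarrow M$ have codimension $d$ and be *non-characteristic*, meaning that no nonzero conormal to $M'$ lies in $SS(F)$. Then every covector in $SS(i^*F)$ is the restriction of one in $SS(F)$. Locally, $i^!F\cong i^*F[-d]$.

**(S3)** Let $G$ be a sheaf on $M\times J$, with support proper over the interval $J$. If $SS(G)$ contains no nonzero covector with zero $M$-component, then $\Gamma(M;G|_{M\times\{s\}})$ is independent of $s$.

**(S4)** Let $\Omega$ be open with smooth boundary. Then $ss(V_\Omega)$ lies in the outward conormal, and $ss(V_{\overline\Omega})$ lies in the inward conormal. Conversely, suppose $ss(F)$ lies in the conormal lift of a separating cooriented hypersurface. Then $F$ is locally constant on the *closed* side into which the coorientation points, and on the opposite *open* side.

The converse in (S4) follows from the definition of microsupport. The opposite conormal is absent, so each stalk on the hypersurface maps isomorphically to the nearby stalk on the positive side.

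### The twisting

Fix $\mathbf e\in Q$. Let $M$ be a submanifold of some $Q\times\mathbb R^j$, and let $M^\pm\subset M$ be the part where $x\ne\mp\mathbf e$. Pull $\mathcal L$ back to $M^+\cap M^-$ using the retraction of $Q\setminus\{\pm\mathbf e\}$ onto the equator.

A **twisted sheaf** $F$ on $M$ consists of sheaves $F^\pm$ on $M^\pm$ and an isomorphism $F^+\cong\mathcal L\otimes F^-$ on the overlap.

Twisted sheaves can be restricted to submanifolds and glued over open covers. Over a subset of $M^+$, or of $M^-$, they are ordinary sheaves. Support and microsupport are well defined because $\mathcal L$ is locally trivial. The local statements (S1), (S2) and (S4) apply to them. For a twisted sheaf $E$ on $Q$, write $E_{\pm\mathbf e}$ for the stalk of $E^\pm$ at $\pm\mathbf e$.

Give $X=Q\times\mathbb R$ the product metric.

**Lemma 3.** *Let $\phi_s$ be a contact isotopy of $S^*X$ whose trajectories project to $X$ with speed at most $c$. There is $\delta>0$ with the following property. Given $s_0$ and a twisted sheaf $F$ on $X$, there is a twisted sheaf $G$ on $X\times(s_0-\delta,s_0+\delta)$, with slices $G_s$, such that:*

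1. *$G_{s_0}\cong F$.*
2. *Each nonzero covector of $SS(G)$ at time $s$ has nonzero $X$-component, with direction in $\phi_s\phi_{s_0}^{-1}(ss(F))$. In particular, $ss(G_s)\subset\phi_s\phi_{s_0}^{-1}(ss(F))$.*
3. *The support of $G_s$ lies within distance $c|s-s_0|$ of that of $F$, and $G_s\ne0$ if $F\neq0$.*

*Proof.* Guillermou–Kashiwara–Schapira [GKS, Proposition 3.2 and Theorem 3.7] give a kernel $\mathcal K$ on $X\times X\times\mathbb R$, over the ground field, with three properties.

- Its slice at $s_0$ is the constant sheaf on the diagonal.
- Its nonzero microsupport lies in the Lagrangian traced by the graphs of $\phi_s\phi_{s_0}^{-1}$.
- Each slice $\mathcal K_s$ has a convolution inverse with transposed support.

For ordinary sheaves, the convolution $\mathcal K\circ F$ satisfies (1) and (2) [GKS, §3].

On the set $\{d(y,y')>c|s-s_0|\}$ the kernel is locally constant. It vanishes there at $s=s_0$, so it vanishes on the whole set. Choose $\delta$ with $c\delta<1/10$.

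Let $O^\pm=\{\pm x\cdot\mathbf e>-1/2\}\subset X$. Extend $F^\pm$ by zero to $X$, convolve with $\mathcal K$, and restrict to $O^\pm\times(s_0-\delta,s_0+\delta)$. Call the result $G^\pm$. By the support bound, it depends only on $F^\pm$ in the $1/5$-neighbourhood of $O^\pm$, which lies in $X^\pm$.

The set $\{(y,y'):y\in O^+\cap O^-,\ d(y,y')<1/5\}$ deformation retracts onto its diagonal. The two pullbacks of $\mathcal L$ to this set are therefore isomorphic, by an isomorphism that is the identity on the diagonal. The projection formula then gives $G^+\cong\mathcal L\otimes G^-$ on the overlap, extending the given isomorphism at $s_0$. So the $G^\pm$ glue to a twisted sheaf satisfying (1), (2) and the support bound in (3).

If $G_s=0$, convolution with $\mathcal K_s^{-1}$ shows that $F^\pm$ vanishes on $\{\pm x\cdot\mathbf e\ge0\}$. Hence $F=0$. ∎

Applying the lemma finitely many times, we can **transport** a twisted sheaf along $\phi_s$, $s\in[0,1]$, in either direction. We will not need uniqueness of the result.

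## 4. The two disks

Let $\ell_\pm=\{(x,\pm\mathbf e):x\cdot\mathbf e=0\}\subset S^*Q$ be the two conormal lifts of the equator. The front of $g_t(\ell_\pm)$ is $\{x\cdot\mathbf e=\pm\sin t\}$, and $g_\pi(\ell_\pm)=\ell_\mp$.

Let $H=\{x\cdot\mathbf e<0\}$ be the open lower hemisphere. Suppose $E$ is a twisted sheaf on $Q$ with $E_{\mathbf e}=0$, and put $V=E_{-\mathbf e}$. By (S4),
$$ss(E)\subset\ell_+\ \Rightarrow\ E\cong V_H,\qquad ss(E)\subset\ell_-\ \Rightarrow\ E\cong V_{\overline H}.\tag{2}$$
Both sheaves on the right are taken in the chart $Q^-$.

A **cap with end** $\ell\subset S^*Q$ is a properly embedded Legendrian $C\subset S^*X$ that is empty over $z\ll0$ and equals the cylinder $\{(x,\eta)\in\ell,\ \theta=\pi/2\}$ over $z\gg0$.

A **sheaf for $C$** is a twisted sheaf $F$ on $X$ that vanishes for $z\ll0$ and has $ss(F)\subset C$. By (S1), over the cylindrical part it is pulled back from a twisted sheaf on $Q$, which we call its **end**.

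Call a cap with end $\ell_\pm$ **standard** if:

- **(a)** the ends of its sheaves are, up to isomorphism, exactly the twisted sheaves $E$ with $ss(E)\subset\ell_\pm$ and $E_{\mathbf e}=0$;
- **(b)** every sheaf for it with zero end is zero.

Let $f\ge0$ be a smooth, non-increasing, compactly supported function on $[0,\infty)$, equal to a positive constant near $0$. Let $r$ denote distance from the axis $\mathbb R\mathbf e$, and set
$$P_\pm=\{v\cdot\mathbf e=\pm f(r)\}\subset X.$$
Let $C_\pm$ be the conormal lift of $P_\pm$ with $q\cdot\mathbf e>0$. These are caps with end $\ell_+$. In $J^1S^n$ they are two copies of the cotangent fibre $\{q=\mathbf e,\ w=0\}$, pushed to opposite sides of the zero section.

On $C_\pm$, the number $q\cdot v$ is a positive multiple of $\pm(f-rf')$. So $\theta\le\pi/2$ on $C_+$ and $\theta\ge\pi/2$ on $C_-$. In particular, $\Psi^a(C_-)=C_-$.

**Proposition 4.** *For odd $a$, both $\Psi^a(C_-)$ and $\Psi^a(C_+)$ are standard caps with end $\ell_+$.*

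*Proof.* **Step 1: the caps $C_-$ and $A(C_+)$ are standard.** They are the two conormal lifts of $P_-$, with ends $\ell_+$ and $\ell_-$ respectively.

By (S4), a sheaf for either cap is locally constant on each side of $P_-$, with one side taken closed. The upper side contains the ray through $\mathbf e$ and a punctured neighbourhood of $0$. So the sheaf vanishes on that side, and its end has zero stalk at $\mathbf e$. The lower side is connected and reaches $z\gg0$, which gives (b).

Conversely, put $\Omega=\{v\cdot\mathbf e<-f(r)\}$. Its closure lies in $X^-$. The sheaves $V_\Omega$ and $V_{\overline\Omega}$ realise all the ends in (2). This proves (a).

**Step 2: an isotopy of caps.** Choose $\beta_1$ equal to $a\beta_0-a\pi$ on $[0,3\pi/4]$ and to $0$ near $\pi$. It also vanishes near $0$. Hence $\Phi_s=\Psi_{s\beta_1}$, $s\in\mathbb R$, is a contact isotopy. Its speed is bounded because it is translation invariant.

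Since $a$ is odd, $\Phi_1A=\Psi_{\beta_1+a\pi}$. This map agrees with $\Psi^a$ on $\{\theta\le\pi/2\}$. The caps
$$C(s)=\Phi_sA(C_+),\qquad 0\le s\le1,$$
therefore run from $A(C_+)$ to $\Psi^a(C_+)$. The end of $C(s)$ is $g_{-sa\pi}(\ell_-)$.

Transport a sheaf for $C(0)$ forwards, or a sheaf for $C(1)$ backwards. This gives sheaves for all $C(s)$, with ends $E_s$.

Restrict the families from Lemma 3 to a fixed large value of $z$. This restriction is non-characteristic, since $\theta=\pi/2$ there. So the $E_s$ are the slices of finitely many consecutive families on $Q\times(\text{interval})$. By (S2), each nonzero covector in the microsupport of such a family has nonzero $Q$-component and lies over the front of $g_{-sa\pi}(\ell_-)$.

**Step 3: the stalks at the poles.** We claim that
$$(E_1)_{\pm\mathbf e}\cong(E_0)_{\pm\mathbf e}[d_\pm],\tag{3}$$
where the integers $d_\pm$ depend only on $a$ and $n$. We treat $+\mathbf e$. The other pole is symmetric because $\mathcal L^{-1}\cong\mathcal L$.

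Divide $[0,1]$ into $|a|$ equal intervals. During each one, the front leaves the equator, collapses to one pole, and returns with the opposite coorientation. It stays in one closed hemisphere.

If this is the lower hemisphere, the families are locally constant near $\mathbf e$, so the stalk at $\mathbf e$ does not change.

Suppose it is the upper hemisphere. Let $D=\{x\cdot\mathbf e\ge-1/2\}\subset Q^+$. The families are locally constant near $\partial D$. Restrict their $+$ components to $D$ and extend by zero. By (S4), this adds only covectors conormal to $\partial D\times(\text{interval})$. So (S3) shows that $\Gamma(D;E_s^+)$ is constant on the interval.

We compute this complex when $ss(E)\subset\ell_\pm$. Split $D$ into the upper hemisphere and the remaining collar. Assign the equator to the hemisphere for $\ell_+$, and to the collar for $\ell_-$.

By (S4), $E^-$ is constant on the corresponding lower hemisphere, say with value $V$. Hence $E^+\cong\mathcal L\otimes V$ on the collar. The collar is $S^{n-1}$ times an interval, so by (1) its compactly supported cohomology vanishes. Only the upper hemisphere contributes, and $E^+$ is constant there. That hemisphere is closed for $\ell_+$ and open for $\ell_-$, so
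$$\Gamma(D;E^+)\cong\begin{cases}E_{\mathbf e}&\text{if }ss(E)\subset\ell_+,\\ E_{\mathbf e}[-n]&\text{if }ss(E)\subset\ell_-.\end{cases}$$
Across this interval, the stalk at $\mathbf e$ therefore changes by a fixed shift $\pm n$. This proves (3).

**Step 4: $C(1)$ is standard.** Let $F$ be a sheaf for $C(1)$ and transport it to $C(0)$. Step 1 and (3) show that the end of $F$ has zero stalk at $\mathbf e$.

If the end of $F$ is zero, then $F$ has compact support, and so does its transport. The transport is then zero by Step 1, and $F=0$ by Lemma 3(3). This proves (b).

Finally, given $V$, take a sheaf for $C(0)$ with end $(V[-d_-])_{\overline H}$ and transport it to $C(1)$. By (3), the new end has stalk $0$ at $\mathbf e$ and stalk $V$ at $-\mathbf e$. By (2) it is $V_H$. This proves (a). ∎

## 5. An invariant of Legendrians in $Y$

Say that a closed Legendrian $K\subset Y\setminus S=S^*X$ **carries a sheaf** if there is a nonzero compactly supported twisted sheaf $F$ on $X$ with $ss(F)\subset K$.

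**Proposition 5.** *Let $K_0,K_1\subset Y\setminus S$ be closed Legendrians that are Legendrian isotopic in $Y$. If $K_0$ carries a sheaf, so does $K_1$.*

*Proof.* An isotopy inside $Y\setminus S$ extends to a compactly supported contact isotopy of $S^*X$. In that case Lemma 3 gives the result.

In general, perturb the isotopy $K_s$ relative to its ends so that its track is transverse to $S$. This is possible because contact vector fields span every tangent space. The track has dimension $n+1$ and $S$ has dimension $n$, so there are finitely many crossings. A further small perturbation makes their times distinct. It suffices to treat one crossing, at time $s_0$. By symmetry we may assume it is at the first core.

*Normal form.* Work in the surgery chart. Transversality says that the projection of the track to $\mathbb R^{n+1}$ is a local diffeomorphism at the crossing. So for $s$ near $s_0$, the part of $K_s$ over a small ball $B$ about $0$ is the conormal lift of one smooth cooriented hypersurface. This hypersurface passes through $0$ at time $s_0$ with nonzero normal velocity.

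A compactly supported isotopy of $\mathbb R^{n+1}$ fixing $0$ lifts to a contact isotopy of $Y$ preserving $S$. After applying one and shrinking $B$, we may assume that the hypersurface at time $s_0$ is $\mathbf e^\perp\cap B$, cooriented by $\mathbf e$.

Take a function $f_0$ as in §4, with support very small compared with $B$. Take a vector field supported in $B$ that equals $f_0(r)\mathbf e$ near $\mathbf e^\perp$. Let $\psi_\epsilon$ be the contact lift of its flow.

Near $(s_0,0)$, the pairs $(s,\epsilon)$ for which $\psi_\epsilon(K_s)$ meets $S$ form a smooth curve transverse to both coordinate axes. So the Legendrians just before and just after the crossing are isotopic in $Y\setminus S$, in some order, to
$$K^\pm=\psi_{\pm\epsilon}(K_{s_0})$$
for small $\epsilon>0$. Over $B$ these are the disks $C_\pm$ with $f=\epsilon f_0$.

Now pass to the coordinates of $S^*X$. The map $\Psi^a$ fixes $\{\theta=\pi/2\}$ pointwise and changes $z$ by a bounded amount. If $\epsilon$ and the support of $f_0$ are small enough, there are thus $z_0<z_1$ such that:

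- over $\{z<z_1\}$, the Legendrian $K^\pm$ equals $\Psi^a(C_\pm)$;
- over $\{z>z_0\}$, we have $K^+=K^-$, and both caps $\Psi^a(C_\pm)$ are cylindrical.

*Exchanging the disks.* Suppose one of $K^\pm$ carries a sheaf $F$. Extend $F|_{\{z<z_1\}}$ constantly in $z$ to a sheaf for the corresponding cap. By Proposition 4 and property (a), the other cap has a sheaf $F'$ with an isomorphic end.

Glue $F'|_{\{z<z_1\}}$ to $F|_{\{z>z_0\}}$. The result is a compactly supported twisted sheaf with microsupport in the other Legendrian. If it were zero, $F$ would vanish on $\{z>z_0\}$. Property (b) would then give $F=0$, a contradiction. ∎

## 6. Proof of Theorem 1

We use three standard results, valid in dimension at least five.

- In an overtwisted contact manifold, the standard Legendrian unknot is loose [CMP, Theorem 1.1].
- Formally isotopic loose Legendrians are Legendrian isotopic [M].
- Near a cusp edge of a front, push the lower sheet through the upper sheet over a compact domain $T$. The resulting *stabilisation* is loose. If $\chi(T)=0$, it is formally isotopic to the original Legendrian [M; CE, Chapter 7].

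Choose a small coordinate chart $\mathbb R^n_y\times\mathbb R_h\subset X^+$. The covectors with positive $dh$-component form a Darboux chart $J^1\mathbb R^n\subset S^*X$. Let $U$ be the standard unknot in it, with front $h=\pm(1-|y|^2)^{3/2}$.

The unknot $U$ carries the sheaf $R_Z$, where
$$Z=\{|y|<1,\ -(1-|y|^2)^{3/2}\le h<(1-|y|^2)^{3/2}\}.$$
This follows from (S4) and the standard cusp computation [KS, §5.3].

Let $U'$ be the stabilisation of $U$ over $T\cong S^1\times D^{n-1}$. It is loose and formally isotopic to $U$. Its front consists of two graphs over the unit disk. They meet along the cusp edge and cross transversally over $\partial T$.

**Claim.** *$U'$ carries no sheaf.*

Let $F$ be a compactly supported twisted sheaf with $ss(F)\subset U'$. It vanishes on the unbounded component of the complement of the front. So it is an ordinary sheaf supported in our chart.

Vertical lines are non-characteristic. By (S2), the restriction of $F$ to such a line has no negative multiple of $dh$ in its microsupport. A nonzero skyscraper has both directions in its microsupport. Hence:

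$(*)$ *If the restriction of $F$ to a vertical line has finite support, it is zero.*

Let $m$ be a point where the two sheets cross. Then $(*)$ applies to the vertical line through $m$. By (S2), both the stalk and the costalk of $F$ at $m$ vanish.

Take a short arc through $m$ that is transverse to both sheets and lies between them on both sides of $m$. It is non-characteristic, so the restriction of $F$ to it also has zero stalk and costalk at $m$. There is an exact triangle
$$\text{costalk}\longrightarrow\text{stalk}\longrightarrow V\oplus V',$$
where $V,V'$ are the stalks on the two halves of the arc. Thus $V=V'=0$.

Every bounded component of the complement of the front is reached by such an arc. So $F$ is supported on the front. Then $(*)$ applies to every vertical line, and $F=0$. This proves the claim.

If $Y$ were overtwisted, $U$ would be loose and hence Legendrian isotopic to $U'$ in $Y$. This contradicts Proposition 5. Therefore $Y$ is tight. ∎

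## 7. An independent proof in dimension five

This section uses neither sheaves nor the model of §2.

A compact symplectic 6-manifold $(W,\omega)$ is a *weak filling* of its oriented boundary $(\Sigma,\ker\alpha)$ if $\alpha\wedge(\omega+t\,d\alpha)^2>0$ on $\Sigma$ for all $t\ge0$ [MNW].

An overtwisted 5-manifold contains a plastikstufe diffeomorphic to $D^2\times S^1$ [BEM, CMP]. Every closed 2-form is exact on it, so it obstructs semipositive weak fillings [MNW, Theorem 4.4]. Every symplectic 6-manifold is semipositive. Hence weakly fillable 5-manifolds are tight.

**Theorem 6.** *For $n=2$ and every even $k$, the manifold $Y_k$ is weakly fillable.*

*Proof.* We use Seidel's deformation [Se]. On $T^*S^2=\{(x,p)\}$, let $\lambda=p\cdot dx$ and $\omega_\epsilon=d\lambda+\epsilon\sigma$, where $\sigma$ is the area form of $S^2$.

The $SO(3)$-action has moment map $x\times p\pm\epsilon x$, with the sign fixed by the orientation of $S^2$. Its norm is $\mu_\epsilon=\sqrt{|p|^2+\epsilon^2}$. This function generates a circle action $g^\epsilon_t$, namely rotation through the angle $t$ about the moment vector. The action preserves $|p|$ and is smooth in all variables away from $\{\epsilon=0,\ p=0\}$. For $\epsilon=0$ it is the normalised geodesic flow.

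Fix $m\in\mathbb Z$ and $c>|m|$. Choose a smooth concave function $\rho$ on $[0,\infty)$ with $\rho(\mu)=c-m\mu$ on $[0,1/2]$ and $\rho(1)=0$. Concavity gives $\rho-\mu\rho'\ge c$.

For $u\in\mathbb C$, put $\nu=|u|^2/2$ and $\varphi=\arg u$. For small $\epsilon>0$,
$$W_\epsilon=\{\nu\le\rho(\mu_\epsilon)\}\subset(T^*S^2\times\mathbb C,\ \omega_\epsilon+d\nu\wedge d\varphi)$$
is a compact symplectic manifold with smooth boundary.

Cover its boundary by two pieces. The outer piece is the part where $|p|>1/8$. The inner piece is $\{|p|<1/4\}\times S^1$, embedded by
$$(y,\varphi)\longmapsto\big(g^\epsilon_{m\varphi}(y),\ \nu=c-m\mu_\epsilon(y),\ \varphi\big).$$
On the inner piece, the symplectic form pulls back to
$$\omega_\epsilon+m\,d\mu_\epsilon\wedge d\varphi-m\,d\mu_\epsilon\wedge d\varphi=\omega_\epsilon.$$

The overlap of the pieces avoids $p=0$. So the pieces, their transition map and their 2-forms all extend smoothly to $\epsilon=0$. We obtain a smooth family of closed manifolds with closed 2-forms $(\Sigma_\epsilon,\Omega_\epsilon)$, where $\Sigma_\epsilon=\partial W_\epsilon$ for $\epsilon>0$.

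On $\Sigma_0$, define $\alpha=\lambda+\nu\,d\varphi$ on the outer piece and $\alpha=\lambda+c\,d\varphi$ on the inner piece. These agree on the overlap, and $d\alpha=\Omega_0$. The inner form is contact. The outer form is contact and induces the boundary orientation, because $\rho-\mu\rho'>0$ makes the Liouville field $p\partial_p+\nu\partial_\nu$ point outwards.

The angle $\varphi$ defines an open book supporting $\alpha$, with binding $\{u=0\}$ and page the unit disk bundle in $(T^*S^2,d\lambda)$. The product trivialisations near the binding and near the zero section differ by $g^0_{m\varphi}$. So the monodromy is $g^0_{2\pi m\chi(|p|)}$, where $\chi=1$ near $0$ and $\chi=0$ near $1$. This is $\tau^{\pm2m}$, with the sign fixed by convention. As $m$ varies, $\Sigma_0$ runs through all $Y_k$ with $k$ even.

Finally, trivialise the family $\Sigma_\epsilon$ near $\epsilon=0$. Then $\Omega_\epsilon=d\alpha+O(\epsilon)$. For small $\epsilon>0$ and all $t\ge0$,
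$$\alpha\wedge(\Omega_\epsilon+t\,d\alpha)^2=(1+t)^2\,\alpha\wedge\big(d\alpha+O(\epsilon)\big)^2>0,$$
since the error term is uniform in $t$. So $W_\epsilon$ is a weak filling. ∎

In dimension five, then, Legendrian surgery can make even a weakly fillable contact manifold overtwisted.
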